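\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\MM}{\mathrm{MM}}
\newcommand{\eps}{\epsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\polylog}{polylog}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Dynamic Eigendecomposition in Subquadratic Bit Complexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the eigenvalues and eigenvectors of a dense $n\times n$ matrix can be maintained to high accuracy in subquadratic time per entry update. Such bounds have been known for the inverse and the determinant since 2004, and the eigenvalue problem had remained open. Our running times are worst-case, count bit operations, and depend polylogarithmically on the accuracy $\eps$.

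Specifically, we maintain all eigenvalues of an arbitrary complex matrix, to backward error $\eps$, in $\Ot(n^{1.536})$ time per update against an oblivious adversary. For Hermitian matrices the algorithm is deterministic and every eigenvalue is correct to within $\eps$. With $\Ot(n^{1.684})$ time per operation we can also report an eigenvector for any eigenvalue. Finally, the extreme eigenvalues of a Hermitian matrix can be maintained deterministically in $\Ot(n^{1.313})$ time. The main step is to show that a long product of eigenbasis updates is backward stable, as Ghadiri, Peng and Vempala showed for a long sequence of Woodbury updates.
\end{abstract}

\tableofcontents

\section{Introduction}

Dynamic linear algebra asks how quickly a function of a matrix can be recomputed after one entry changes. Sankowski \cite{San04} gave subquadratic algorithms for the inverse and the determinant, and van den Brand, Nanongkai and Saranurak \cite{BNS19} improved them. These algorithms were analyzed by counting field operations, although over the rationals their numbers can have $\Omega(n)$ bits. Ghadiri, Peng and Vempala \cite{GPV23} showed how to avoid this cost. A rounded inverse is the exact inverse of a nearby matrix, and the distance to that matrix grows only additively under Woodbury updates. Logarithmically many bits therefore suffice for polynomially many updates of a well-conditioned matrix. This was extended to determinants and matrix formulas in \cite{ABGZ24}.

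Much less is known about the spectrum. A general matrix can be diagonalized from scratch in $\Ot(n^\omega)$ bit operations \cite{BGKS23}. A Hermitian eigendecomposition can be updated in $\Ot(n^2)$ arithmetic operations by solving a secular equation and applying the fast multipole method \cite{BNS78,GE95,Sob25}. Frandsen and Sankowski \cite{FS11} maintain the characteristic polynomial and eigenvalues of a generic matrix in $\Ot(n^2)$ exact operations. Subquadratic algorithms were known for the dominant eigenvalue of a symmetric matrix. They simulate the power method, so their cost is polynomial in $1/\eps$ \cite{BNS19,AS25}.

Very recently, van den Brand, Karczmarz and Patel \cite{BKP26} maintained the Frobenius form and characteristic polynomial of a generic matrix over a finite field in subquadratic time. They explain that they avoid diagonalization because ``even just maintaining the eigenvalues or eigenvectors is not known in subquadratic time'' \cite[Section 3.1]{BKP26}. We solve this problem. Our algorithms use numbers of polylogarithmic length and assume nothing about eigenvalue gaps, conditioning or diagonalizability.

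\subsection{Results}

Throughout, $A\in\C^{n\times n}$ has spectral norm $\norm A\le1$ at all times, $0<\eps<1/2$, and entries are fixed-point numbers with $O(\log(n/\eps))$ bits. Other inputs can be scaled and rounded. An \emph{update} changes one entry, or one conjugate pair of entries in the Hermitian case. Time means bit operations, and $\Ot$ hides $\polylog(n/\eps)$ factors. We write $\MM(a,b,c)$ for the cost of multiplying an $a\times b$ matrix by a $b\times c$ matrix.

\begin{definition}
An \emph{$\eps$-diagonalization} of $A$ is a pair $(V,\Lambda)$, with $\Lambda$ diagonal, such that
\[
\norm{A-V\Lambda V^{-1}}\le\eps\qquad\text{and}\qquad\norm V,\norm{V^{-1}}\le(n/\eps)^{O(1)}.
\]
A data structure \emph{maintains} one if, after every update, there is such a pair for which it outputs $\Lambda$ and can return any row of $V$ or column of $V^{-1}$ to within $\eps$.
\end{definition}

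\begin{theorem}[General matrices]\label{thm:general}
For $1\le k\le n$, a randomized data structure maintains an $\eps$-diagonalization of $A$ with preprocessing time $\Ot(n^\omega)$ and worst-case update and query time
\begin{equation}\label{eq:time}
\Ot\left(nk+\frac{n}{k^2}\,\MM(n,k,k)\right).
\end{equation}
For the best $k$ this is $\Ot(n^{1.536})$. Each answer is correct with high probability, provided the updates do not depend on the random bits.
\end{theorem}

Here ``with high probability'' means $1-n^{-C}$ for any chosen constant $C$. For Hermitian matrices no randomness is needed, so the updates may depend on earlier answers.

\begin{theorem}[Hermitian matrices]\label{thm:hermitian}
If $A$ is Hermitian at all times, a deterministic data structure achieves the bounds of Theorem~\ref{thm:general} with $V$ unitary and $\Lambda$ real.
\end{theorem}

By Weyl's inequality, this gives all $n$ eigenvalues to additive error $\eps$. Applied to $\left[\begin{smallmatrix}0&A\\A^*&0\end{smallmatrix}\right]$, it gives all singular values of an arbitrary matrix. Two row queries also give any entry of $Vf(\Lambda)V^*$, where $f$ is an efficiently computable function chosen at query time. If $f$ has Lipschitz constant $\ell$, this matrix is within $\ell\sqrt n\,\eps$ of $f(A)$.

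A row of $V$ contains one coordinate of every eigenvector. A whole eigenvector costs more, but is still available in subquadratic time.

\begin{theorem}[Eigenvectors]\label{thm:vectors}
Both data structures can be extended so that, given any current diagonal entry $\lambda$ of $\Lambda$, they return a vector $v\ne0$ with $\norm{Av-\lambda v}\le\eps\norm v$. The preprocessing time becomes $\Ot(\frac nk\MM(n,k,n))$, and the worst-case update and query time becomes
\[
\Ot\left(nk+k^\omega+\frac n{k^2}\,\MM(n,k,n)\right).
\]
For the best $k$ this is $\Ot(n^{1.684})$.
\end{theorem}

Our last result is a faster algorithm for the ends of the spectrum. It covers the spectral norm of a matrix, and the spectral gap and algebraic connectivity of an undirected graph.

\begin{theorem}[Extreme eigenvalues]\label{thm:extreme}
Fix $0<a\le b<1$. For Hermitian $A$, a deterministic data structure returns the $r$th largest eigenvalue to within $\eps$, for any queried $r\le n^a$. Its preprocessing time is $\Ot(n^\omega)$, and its worst-case update and query time is
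\[
\Ot\left(n^{a+b}+\frac{\MM(n,n^a,n^b)}{n^a}+\frac{\MM(n,n^b,n)}{n^b}+n^{a\omega}\right).
\]
For $a=0.512$ and $b=0.8$ this is $\Ot(n^{1.313})$.
\end{theorem}

The first three terms are the bound of \cite{BNS19} for one entry of a dynamic inverse, and the fourth is smaller at these parameters. Compared with their algorithm for the dominant eigenvalue, the dependence on the accuracy drops from polynomial to polylogarithmic.

\subsection{Techniques}

Suppose $A=V\Lambda V^{-1}$. In the basis $V$, an update produces $\Lambda+xy^\top$. The eigenvector matrix $C$ of this matrix is a scaled Cauchy matrix, which can be found and applied in nearly linear time. After $t$ updates the eigenbasis is $V_t=V_0C_1\cdots C_t$. We keep recent factors separately and multiply them into an explicit matrix every $k$ steps.

The factors can have polynomially large norms, so a step-by-step error bound loses $\log n$ bits per update. We avoid this loss with the idea of \cite{GPV23}: we regard the computed state as the \emph{exact} diagonalization of a nearby matrix. Its conditioning is then a property of that matrix and does not depend on the history. In particular, every partial product $C_{s+1}\cdots C_t=V_s^{-1}V_t$ is polynomially bounded. Each rounding error is amplified only once, and the errors add up.

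This argument needs the nearby matrices to have separated eigenvalues and well-conditioned eigenvectors. For general matrices, one Gaussian perturbation ensures this for many updates at once \cite{BGKS23}. For Hermitian matrices we round the eigenvalues to distinct grid points. Arbitrary rounding is a full-rank change, which would destroy the structure that makes rebuilding fast. We show that a suitable rounding is itself a tiny \emph{rank-one} update (Lemma~\ref{lem:round}).

For extreme eigenvalues we split $A$ at a threshold $\theta$, as $\min(A,\theta)+(A-\theta)_+$. The second part has low rank. To the right of $\theta$, the resolvent of the first part can be interpolated from polylogarithmically many shifts. We maintain these inverses by the Woodbury identity, and they also suffice to move the threshold.

\subsection{Discussion}

The closest earlier work is \cite{BKP26}. It already uses the scheme of a stored basis times a matrix of low displacement rank, in its case Toeplitz-like, and obtains the trade-off \eqref{eq:time} in field operations. Running that algorithm over the rationals does not give a subquadratic running time for eigenvalues. For example, $A=I/2$ has characteristic polynomial $(z-1/2)^n$, whose coefficients occupy $\Omega(n^2)$ bits. Changing the constant coefficient by $2^{-b}$ moves the roots by $2^{-b/n}$, so short approximations of the coefficients do not suffice either.

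Several other ingredients are known. The secular equation and its use in divide and conquer are from \cite{BNS78,Cup81}. Gu and Eisenstat \cite{GE95} use L\"owner's formula to realize computed eigenvalues as exact ones. Fast summation is due to \cite{GR87}; see \cite{Pan15} for its use with Cauchy-like matrices. Root finding by local polynomial approximation appears in \cite{Mor21}, and rational approximation is used for low-rank updates of matrix functions in \cite{BCKS21}. We prove the versions that we need.

For non-normal matrices our guarantee is a backward error, as in the static algorithm of \cite{BGKS23}. The eigenvalues themselves can be very sensitive: placing $\eps$ in the corner of a Jordan block moves them by $\eps^{1/n}$. We do not optimize logarithmic factors.

\paragraph{Outline.}
Section~\ref{sec:one} treats a single update, and Section~\ref{sec:chain} treats a long sequence. Section~\ref{sec:diag} proves Theorems~\ref{thm:general}, \ref{thm:hermitian} and \ref{thm:vectors}. Section~\ref{sec:extreme} proves Theorem~\ref{thm:extreme}.

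\subsection{Notation and Preliminaries}

\paragraph{Linear algebra.}
We assume that $n$ exceeds a large constant. The all-ones vector is $\one$, and $\gap(M)$ is the least distance between two eigenvalues of $M$, counted with multiplicity. For Hermitian $M$, $\lambda_r(M)$ is the $r$th largest eigenvalue, and $M_+$ is obtained by replacing negative eigenvalues by zero.

Besides the theorems of Weyl and Bauer--Fike and eigenvalue interlacing, we use three standard facts about Hermitian $M,M'$ \cite{Bha97,HJ13}. If $f$ is $1$-Lipschitz, then $\norm{f(M)-f(M')}_F\le\norm{M-M'}_F$. If $M,M'\succeq0$, then $\norm{M^{1/2}-M'^{1/2}}\le\norm{M-M'}^{1/2}$. If $R\succ0$, then $\lambda_r(R^{1/2}MR^{1/2})=t\lambda_r(M)$ for some $t\ge\lambda_{\min}(R)$ (Ostrowski's theorem).

\paragraph{Matrix multiplication.}
Bounds involving $\MM$ or $\omega$ hold up to a factor $n^\eta$, for any fixed $\eta>0$. Numerical exponents are rounded up to absorb this factor. Let $\omega(x)$ be the exponent of $\MM(n,n^x,n)$. We use $\omega\le9/4$ \cite{Ope26} and
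\begin{equation}\label{eq:rect}
\omega(x)\le1+x+\frac1{4x}\qquad(x\ge1/2),
\end{equation}
from \cite{Uzn26}. These recent bounds affect only the numerical exponents. With the bounds of \cite{ADV25}, our three exponents are $1.58$, $1.724$ and $1.407$.

\paragraph{Precision.}
Let $L\ge n$ be a large power of two. A quantity is computed \emph{to high accuracy} if, for every constant $c$, it can be computed to within $L^{-c}$ in the stated time. In our applications $\log L=O(\log(n/\eps))$. Consider a constant-depth formula made of sums, products, inverses and scalar square roots, in which all operands and inverses have norm $L^{O(1)}$. If its inputs are known to high accuracy, so is its value. Matrix inversions in such a formula take matrix multiplication time, up to $\polylog L$ factors \cite{DDH07}. We use this without further comment for formulas of constant depth. Longer recurrences are analyzed explicitly.

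\begin{fact}[\cite{BGKS23}, the tail bound of Section 3 and Theorem 1.6]\label{fact:bgks}
Let $\norm A\le1$ and $0<\gamma<1/2$.
\begin{enumerate}
\item[(a)] Let $G_n$ have independent centered complex Gaussian entries of variance $1/n$. For every $C$ there is $C'$ such that the following holds with probability $1-O(n^{-C})$. We have $\norm{G_n}\le4$, and $A+\gamma G_n$ has gap at least $(\gamma/n)^{C'}$ and an eigenvector matrix of condition number at most $(n/\gamma)^{C'}$.
\item[(b)] In time $n^\omega\polylog(n/\gamma)$, with probability at least $1-14/n$, one can compute $V$ and a diagonal $\Lambda$ with $\norm{A-V\Lambda V^{-1}}\le\gamma$ and $\norm V\norm{V^{-1}}\le32n^{2.5}/\gamma$.
\end{enumerate}
\end{fact}

\begin{fact}[\cite{Sob25}]\label{fact:trid}
Given Hermitian $A$ with $\norm A\le1$, one can deterministically compute $Q$ and a Hermitian tridiagonal $T$ with $\norm{QQ^*-I}\le\gamma$ and $\norm{A-QTQ^*}\le\gamma$, in time $n^\omega\polylog(n/\gamma)$.
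\end{fact}

\begin{fact}[see \cite{Pan02}]\label{fact:roots}
The roots of a nonzero polynomial with Gaussian rational coefficients can be approximated to within $2^{-b}$ deterministically, in time polynomial in $b$ and the input length.
\end{fact}

\section{Rank-One Updates of a Diagonal Matrix}\label{sec:one}

This section shows how to diagonalize $\Lambda+xy^\top$ implicitly in nearly linear time. We begin with two routines for Cauchy matrices.

\subsection{Products with Cauchy Matrices}

Let $\lambda_1,\dots,\lambda_n$ and $z_1,\dots,z_m$ be complex numbers of modulus $L^{O(1)}$, where $m\le L^{O(1)}$. Let $\tau=L^{-O(1)}$ be a power of two. Two half-open dyadic squares of equal side are \emph{neighbors} if their closures meet. Call $(i,j)$ \emph{near} if the squares of side $\tau$ containing $\lambda_i$ and $z_j$ are neighbors, and \emph{far} otherwise. Near pairs have $|z_j-\lambda_i|<3\tau$, and far pairs have $|z_j-\lambda_i|\ge\tau$.

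Two squares of equal side at least $\tau$ are \emph{partners} if they are not neighbors but their parents are. Partners $S,S'$ define a \emph{block} $I\times J$, where $I=\{i:\lambda_i\in S\}$ and $J=\{j:z_j\in S'\}$. The nonempty blocks partition the far pairs and can be listed by sorting. A square has at most $27$ partners, and $O(\log L)$ side lengths occur. Hence
\begin{equation}\label{eq:blocks}
\sum_{\text{blocks}}(|I|+|J|)=O((n+m)\log L).
\end{equation}
Let $S$ have center $\zeta$ and side $s$. For $\lambda\in S$ and $z\in S'$ we have $|\lambda-\zeta|/s\le1/\sqrt2$ and $s/|z-\zeta|\le2/3$. Thus $O(\log L)$ terms of
\begin{equation}\label{eq:multipole}
\frac1{z-\lambda}=\sum_{r\ge0}\left(\frac{\lambda-\zeta}{s}\right)^r\frac{s^r}{(z-\zeta)^{r+1}}
\end{equation}
give high accuracy. Only numbers of modulus below one are raised to powers, so $O(\log L)$ bits suffice.

\begin{lemma}[Fast summation]\label{lem:sum}
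Let $|w_i|\le L^{O(1)}$. The sums $\sum_i w_i/(z_j-\lambda_i)$ and $\sum_i\log|z_j-\lambda_i|$, restricted to far pairs, can be computed to high accuracy for all $j$ in time $(n+m)\polylog L$.
\end{lemma}
\begin{proof}
For each block and each retained $r$, sum the factors of \eqref{eq:multipole} that depend on $i\in I$, and then evaluate at each $j\in J$. The cost follows from \eqref{eq:blocks}. For the second sum use
$\log|z-\lambda|=\log|z-\zeta|-\re\sum_{r\ge1}\frac1r\bigl(\frac{\lambda-\zeta}{z-\zeta}\bigr)^r$.
\end{proof}

\begin{lemma}[Dense times Cauchy-like]\label{lem:dense}
Let $m=n$ and $k\le n$. Let $X,Y\in\C^{n\times k}$ and $M\in\C^{n\times n}$ have norm $L^{O(1)}$. Define $F_{ij}=(XY^\top)_{ij}/(z_j-\lambda_i)$ on far pairs and $F_{ij}=0$ on near pairs. Then $MF$ can be computed to high accuracy in time $(\frac nk\MM(n,k,k)+nk^2)\polylog L$.
\end{lemma}
\begin{proof}
We add the contributions $M_{:,I}F_{I,J}$ of all blocks. By \eqref{eq:multipole}, $F_{I,J}$ is, to high accuracy, a sum of $O(\log L)$ products of an $|I|\times k$ matrix and a $k\times|J|$ matrix. If $|I|+|J|\ge k$, multiplying by one such product costs $O((|I|+|J|)/k)\MM(n,k,k)$.

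Form the remaining blocks explicitly, each with $O(k^2(|I|+|J|))$ operations. Group them so that the sum of $|I|+|J|$ in a group is less than $2k$, and is at least $k$ in all but one group. For a group, concatenate the matrices $M_{:,I}$ and multiply by the block-diagonal matrix of the $F_{I,J}$. This costs $O(\MM(n,k,k))$. Now apply \eqref{eq:blocks}.
\end{proof}

\subsection{Solving the Secular Equation}

\begin{lemma}[One update]\label{lem:secular}
Let $\Lambda=\diag(\lambda_i)$ and $M=\Lambda+xy^\top$. Suppose $\norm\Lambda\le L$, $\gap(\Lambda)\ge1/L$, and $1/L\le|x_i|,|y_i|\le L$ for all $i$.
\begin{enumerate}
\item[(a)] Every eigenvalue of $M$ is at distance more than $L^{-8}$ from every $\lambda_i$.
\item[(b)] Suppose also that $\gap(M)\ge1/L$ and that $M$ has an eigenvector matrix $C$ with $\norm{C},\norm{C^{-1}}\le L$. Then its eigenvalues can be computed to high accuracy in time $n\polylog L$.
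\item[(c)] If in addition $\one^\top C=\one^\top$, then $C$, $C^{-1}$ and their transposes can be applied to vectors of norm $L^{O(1)}$, to high accuracy, in the same time. If instead $\Lambda$ is real and $y=\bar x$, this holds for a unitary eigenvector matrix $C$.
\end{enumerate}
The algorithms are deterministic, and the columns of $C$ are ordered as the computed eigenvalues.
\end{lemma}
\begin{proof}
Put $f(z)=1-\sum_ix_iy_i/(z-\lambda_i)$. Then $\det(z-M)=f(z)\prod_i(z-\lambda_i)$. The poles are distinct and their residues are nonzero, so the eigenvalues $\mu_j$ of $M$ are exactly the zeros of $f$.

(a) If $0<|z-\lambda_i|\le L^{-8}$, the $i$th term has modulus at least $L^6$. The other terms total at most $1+2L^4$. Thus $f(z)\ne0$.

(b) Let $d(z)=\min_j|z-\mu_j|$. The Sherman--Morrison formula gives $1/f(z)=1+y^\top(z-M)^{-1}x$. Since $\norm x\norm y\le L^3$ and $\norm{(z-M)^{-1}}\le L^2/d(z)$,
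\begin{equation}\label{eq:flower}
|f(z)|\ge\tfrac12\min\{1,d(z)/L^5\}.
\end{equation}

For each power of two $r\in[L^{-8}/16,L^3]$, list the points $\zeta\in r(\Z+\mathrm i\Z)$ with $4r\le\min_i|\zeta-\lambda_i|\le17r$. There are $O(n\log L)$ pairs $(\zeta,r)$, and sorting finds them. The discs $D(\zeta,r)$ cover the $\mu_j$. Indeed, $\min_i|\mu_j-\lambda_i|$ lies in $(L^{-8},3L^3]$, hence in $[8r,16r)$ for one of these $r$. The grid point nearest to $\mu_j$ is then on the list.

Fix a target error $\theta=L^{-c}$ with $c\ge10$, and put $\sigma=\theta/(4L^5)$. On $D(\zeta,3r)$ the function $f$ is analytic and bounded by $L^{O(1)}$. By Cauchy's estimates, its interpolant at $p$ equally spaced points of $|z-\zeta|=2r$ has error $L^{O(1)}(2/3)^p$ on $D(\zeta,2r)$. Errors in the sampled values are amplified by at most $p$. Take $p=O(\log L)$ and compute all samples with one call to Lemma~\ref{lem:sum}, choosing $\tau$ so small that every pair is far. For each disc this gives a polynomial $q$ of degree $O(\log L)$ with $|q-f|\le\sigma$ on $D(\zeta,2r)$.

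By \eqref{eq:flower}, every root of $q$ in $D(\zeta,2r)$ is within $\theta$ of an eigenvalue. Conversely, let $\mu_j\in D(\zeta,r)$. On the circle $|z-\mu_j|=\theta$ we have $|f|\ge2\sigma$, so Rouch\'e's theorem gives a root of $q$ inside it. Compute the roots of each $q$ to within $\theta$ by Fact~\ref{fact:roots}, and keep those in $D(\zeta,3r/2)$. Every kept point is within $2\theta$ of an eigenvalue, and every eigenvalue is within $2\theta$ of a kept point. Since $\gap(M)\ge1/L$, we can remove duplicates by sorting the points into grid cells of side $4\theta$ and comparing neighboring cells.

(c) Define $\widehat C_{ij}=x_i/(\mu_j-\lambda_i)$ and $\widehat W_{ji}=y_i/(\mu_j-\lambda_i)$. Since $f(\mu_j)=0$, their columns and rows, respectively, are right and left eigenvectors. Their norms lie between $L^{-O(1)}$ and $L^{O(1)}$. By (a), (b) and Lemma~\ref{lem:sum}, we can apply both matrices and their transposes.

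The eigenvalues are distinct, so $\widehat W\widehat C=\diag(d)$ with $d=\widehat W\widehat C\one$. Therefore
\[
C=\widehat C\diag(s)^{-1},\qquad C^{-1}=\diag(s)\diag(d)^{-1}\widehat W,
\]
where $s=\widehat C^\top\one$ in the first case and $s_j=\sqrt{d_j}$ in the Hermitian case. The bounds on $\norm C$ and $\norm{C^{-1}}$ imply $|s_j|,|d_j|\ge L^{-O(1)}$. Hence these formulas can be evaluated to high accuracy.
\end{proof}

We also need a static Hermitian eigensolver. The following is the divide-and-conquer method of \cite{Cup81,GE95}, which is analyzed for the real RAM in \cite{Sob25}.

\begin{lemma}[Static Hermitian diagonalization]\label{lem:static}
Let $A$ be an $m\times m$ Hermitian matrix with $\norm A\le1$, and let $0<\sigma<1/2$. In deterministic time $m^\omega\polylog(m/\sigma)$ we can compute a real diagonal $\Lambda$, and a matrix within $\sigma$ of a unitary $V$, such that $\norm{A-V\Lambda V^*}\le\sigma$.
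\end{lemma}
\begin{proof}
By Fact~\ref{fact:trid} we may assume that $A$ is tridiagonal. Write $A=\diag(A_1,A_2)+uu^*$, where the blocks have half the size and $u$ has two bounded entries. Each diagonal entry is altered at most twice in the whole recursion, so norms remain $O(1)$.

Diagonalize the blocks recursively, obtaining $(V',\Lambda')$, and compute $x\approx V'^*u$. Let $\gamma$ be a small power of two. Move the entries of $\Lambda'$ by $O(m\gamma)$ to distinct multiples of $\gamma$. Replace entries of $x$ of modulus below $\gamma$ by $\gamma$. Interlacing and Lemma~\ref{lem:secular}(a) give $\gap(\Lambda'+xx^*)\ge\gamma^8$. Parts (b) and (c), with $L=\gamma^{-8}$, then give its eigenvalues and let us multiply the approximation of $V'$ by its unitary eigenvector matrix. This takes time $m^2\polylog(1/\gamma)$ for error $\gamma$.

All exact factors are unitary. Each of the $O(\log m)$ levels therefore adds $\gamma$ to the error in $V$ and $O(m\gamma)$ to the backward error. Take $\gamma$ to be a small constant times $\sigma/m^2$.
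\end{proof}

\section{Eigenbasis Maintenance Stability}\label{sec:chain}

We now study a long sequence of updates. Let $K\ge n$ be a power of two with $K=(n/\eps)^{O(1)}$, and let $\delta=K^{-c}$ for a large integer constant $c$. We write $O_*(\delta)$ for a quantity of norm at most $K^{c_0}\delta$, where $c_0$ is an absolute constant \emph{that does not depend on $c$}. We choose $c$ last.

\begin{definition}[Chain]\label{def:chain}
A \emph{chain} consists of pairs $(V_t,\Lambda_t)$ for $0\le t\le T\le K$, with $\Lambda_t$ diagonal, and vectors $x_t,y_t$ for $t\ge1$. We require
\[
\norm{V_t},\norm{V_t^{-1}},\norm{\Lambda_t},\norm{x_t},\norm{y_t}\le K,\qquad\gap(\Lambda_t)\ge1/K,
\]
and that $C_t=V_{t-1}^{-1}V_t$ satisfies
\begin{equation}\label{eq:link}
\norm{(\Lambda_{t-1}+x_ty_t^\top)C_t-C_t\Lambda_t}\le K^3\delta.
\end{equation}
The $t$th \emph{link} consists of $\Lambda_t,x_t,y_t$, stored with $O(\log K)$ bits per entry, and an $\Ot(n)$-time routine. The routine applies $C_t$, $C_t^{-1}$ or their transposes to any vector of norm at most $1/\delta$, with error at most $\delta$, and returns $O(\log K)$ bits per entry.
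\end{definition}

The matrices $V_t$ are exact objects of the analysis and are never stored exactly. Put $P_{s,t}=C_{s+1}\cdots C_t=V_s^{-1}V_t$. Multiplying \eqref{eq:link} by $C_t^{-1}$ on both sides and transposing shows that $(V_t^{-\top},\Lambda_t,y_t,x_t)$ satisfies the same conditions, with $O_*(\delta)$ in \eqref{eq:link}. Everything below therefore applies to $V_t^{-\top}$ as well.

\begin{lemma}[Additive error along a chain]\label{lem:stable}
Let $s\le t$.
\begin{enumerate}
\item[(a)] For $\norm u\le K^2$, we can compute $P_{s,t}u$ and $P_{s,t}^\top u$ to within $K^3\delta$ in time $\Ot(n(t-s+1))$.
\item[(b)] Let $X$ and $Y$ have columns $P_{s,j-1}x_j$ and $P_{j-1,t}^\top y_j$, for $s<j\le t$. Then
\[
P_{s,t}\Lambda_t-\Lambda_sP_{s,t}=XY^\top+O_*(\delta).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Every partial product has norm at most $K^2$. For (a), apply the routines in succession. The final error is a sum of at most $K$ local errors, each multiplied by one partial product. The same bound shows inductively that all intermediate vectors have norm below $1/\delta$. For (b), use \eqref{eq:link} in the telescoping sum
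\[
P_{s,t}\Lambda_t-\Lambda_sP_{s,t}=\sum_{j=s+1}^tP_{s,j-1}(C_j\Lambda_j-\Lambda_{j-1}C_j)P_{j,t}.\qedhere
\]
\end{proof}

Part (b) determines an entry of $P_{s,t}$ unless the corresponding old and new eigenvalues are close. They may even coincide, for instance when an update is undone. We recover all such entries from one extra matrix-vector product.

\begin{lemma}[Rebuilding]\label{lem:rebuild}
Let $0\le t-s\le k\le n$ and $\norm M\le2K$. We can compute $MP_{s,t}$ with error $O_*(\delta)$ in time $\Ot(\frac nk\MM(n,k,k)+nk^2)$.
\end{lemma}
\begin{proof}
Write $P=P_{s,t}$. Compute $X$, $Y$ and $P\one$ by Lemma~\ref{lem:stable}(a), in time $\Ot(nk^2)$. Let $\lambda_i$ and $z_j$ be the entries of $\Lambda_s$ and $\Lambda_t$, and put $\tau=1/(8K)$. Define $F$ from the computed $X,Y$ as in Lemma~\ref{lem:dense}. By Lemma~\ref{lem:stable}(b), $F_{ij}=P_{ij}+O_*(\delta)$ on far pairs.

Since $6\tau<\gap(\Lambda_t)$, each row $i$ contains at most one near pair $(i,j)$. For that pair,
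\[
P_{ij}=(P\one-F\one)_i+O_*(\delta).
\]
The vector $F\one$ takes $k$ calls to Lemma~\ref{lem:sum}. We thus obtain $N$ with at most $n$ nonzero entries and $P=F+N+O_*(\delta)$. Compute $MF$ by Lemma~\ref{lem:dense} and $MN$ directly.
\end{proof}

\begin{theorem}[Eigenbasis data structure]\label{thm:ds}
There is a deterministic data structure that receives a chain one link at a time and supports the following operations.
\begin{itemize}
\item \textsc{Initialize}: receives $\Lambda_0$ and approximations of $V_0$ and $V_0^{-1}$ with error at most $\delta$.
\item \textsc{Append}: receives the next link.
\item \textsc{Query}$(i)$: returns row $i$ of the current $V_t$ and column $i$ of $V_t^{-1}$, with error $O_*(\delta)$.
\end{itemize}
The worst-case time of \textsc{Append} and \textsc{Query} is \eqref{eq:time}.
\end{theorem}
\begin{proof}
We describe the procedure for $V_t$, and run it also for $V_t^{-\top}$. For each multiple $t$ of $k$ we compute a \emph{checkpoint} $\widetilde V_t$, by applying Lemma~\ref{lem:rebuild} with $s=t-k$ and $M=\widetilde V_s$. This work is spread over the next $k$ calls to \textsc{Append}, which gives \eqref{eq:time}.

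As long as $\norm{\widetilde V_s}\le2K$, we have $\widetilde V_t=\widetilde V_sP_{s,t}+O_*(\delta)$. Since $P_{s,t}V_t^{-1}=V_s^{-1}$,
\[
\widetilde V_tV_t^{-1}-I=(\widetilde V_sV_s^{-1}-I)+O_*(\delta).
\]
The previous error appears with coefficient one, and the bound on the last term does not depend on it. There are at most $K$ checkpoints, so $\widetilde V_t=V_t+O_*(\delta)$ for all of them. For large $c$ this also preserves $\norm{\widetilde V_t}\le2K$.

The latest finished checkpoint is at most $2k$ links old. A query reads one of its rows and applies Lemma~\ref{lem:stable}(a).
\end{proof}

\section{Dynamic Diagonalization}\label{sec:diag}

It suffices to handle $3n$ updates after $\Ot(n^\omega)$ preprocessing. To see this, start a new instance every $n$ updates. It preprocesses its starting matrix during the next $n$ updates, reading old entries from a log of changes. It catches up at double speed during the following $n$ updates, and then answers queries for $n$ updates. The first instance serves the first $3n$ updates. The extra cost is $\Ot(n^{\omega-1})$ per update. This is within \eqref{eq:time}, because $\MM(n,n,n)=O((n/k)^2\MM(n,k,k))$.

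\subsection{General Matrices}

Let $A_0,\dots,A_{3n}$ be the successive matrices. Draw $G=(\eps/8)G_n$ and an independent standard complex Gaussian vector $g$. We normalize eigenvector matrices by
\begin{equation}\label{eq:normal}
g^\top V=\one^\top.
\end{equation}
This avoids computing column norms, which would take quadratic time. If $V$ satisfies \eqref{eq:normal}, then $VC$ satisfies it exactly when $\one^\top C=\one^\top$.

\begin{lemma}[Conditioning of all nearby matrices]\label{lem:near}
There is $K=(n/\eps)^{O(1)}$, with $K\ge4n/\eps$, for which the following holds with high probability. We have $\norm G\le\eps/2$. Moreover, for all $t\le3n$, every $B$ with $\norm{B-A_t-G}\le K^{-5}$ has $\gap(B)\ge4/K$ and an eigenvector matrix $V$ satisfying \eqref{eq:normal} and $\norm V,\norm{V^{-1}}\le K/4$.
\end{lemma}
\begin{proof}
Apply Fact~\ref{fact:bgks}(a) and a union bound over $t$. For a unit eigenvector $u$ of $A_t+G$, the number $g^\top u$ is a standard complex Gaussian. With high probability, all these numbers have modulus between $n^{-O(1)}$ and $n$. Hence, for a suitable $K$, we have $A_t+G=U_tD_tU_t^{-1}$, where $U_t$ satisfies \eqref{eq:normal}, $\norm{U_t^{\pm1}}\le K/8$, and $\gap(D_t)\ge8/K$.

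Write $U_t^{-1}BU_t=D_t+F$, so that $\norm F\le K^{-3}$. By Bauer--Fike and continuity, exactly one eigenvalue $\mu_j$ of $B$ lies within $K^{-3}$ of the $j$th entry of $D_t$. This proves the gap bound.

Deleting row and column $j$ from $\mu_j-D_t-F$ leaves a matrix whose inverse has norm at most $K$. So $D_t+F$ has an eigenvector $e_j+h_j$ with $\norm{h_j}\le K^{-2}$. Divide it by $1+\one^\top h_j$. The resulting columns form a matrix $I+H$ with column sums one and $\norm H\le3nK^{-2}\le1/2$. Take $V=U_t(I+H)$.
\end{proof}

An update $A_t=A_{t-1}+\alpha e_pe_q^\top$, where $|\alpha|\le2$, is processed as follows.

\begin{center}
\fbox{\begin{minipage}{0.92\textwidth}
\textbf{Algorithm 1:} \textsc{Update}$(p,q,\alpha)$
\begin{enumerate}
\item Use \textsc{Query} to compute $x_t\approx\alpha V_{t-1}^{-1}e_p$ and $y_t\approx V_{t-1}^\top e_q$.
\item Replace every entry of $x_t$ and $y_t$ of modulus below $\delta$ by $\delta$.
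\item Apply Lemma~\ref{lem:secular} to $M=\Lambda_{t-1}+x_ty_t^\top$, with $L=1/\delta$. Let $\Lambda_t$ hold its eigenvalues to within $\delta$, and let $C_t$ be its eigenvector matrix with $\one^\top C_t=\one^\top$.
\item \textsc{Append} this link and output $\Lambda_t$.
\end{enumerate}
\end{minipage}}
\end{center}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Condition on the event in Lemma~\ref{lem:near}, and put $B_t=V_t\Lambda_tV_t^{-1}$. We show by induction that the algorithm produces a chain, that $V_t$ satisfies \eqref{eq:normal} with $\norm{V_t^{\pm1}}\le K/4$, and that
\begin{equation}\label{eq:invariant}
\norm{B_t-A_t-G}\le(t+1)\beta.
\end{equation}
Here $\beta=O_*(\delta)$ is a fixed bound on the error of one step. We choose $c$ so that $K\beta\le K^{-5}$.

To initialize, sample $G$ and $g$ to high accuracy and apply Fact~\ref{fact:bgks}(b) to $(A_0+G)/2$ with $\gamma=\delta$. Check the condition number and residual in Frobenius norm, allowing a factor $O(n)$, and repeat on failure. A constant number of trials succeeds with high probability. The result is an exact diagonalization of a matrix within $O_*(\delta)$ of $A_0+G$. By Lemma~\ref{lem:near}, rescaling the columns to satisfy \eqref{eq:normal} gives $V_0$ with the required bounds. Compute $V_0$, $V_0^{-1}$ and $\Lambda_0$ to within $\delta$.

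Suppose the claim holds at time $t-1$. By Theorem~\ref{thm:ds}, Steps 1 and 2 have error $O_*(\delta)$. Hence $\norm{x_t},\norm{y_t}\le K$, and
\[
B':=V_{t-1}MV_{t-1}^{-1}=B_{t-1}+\alpha e_pe_q^\top+O_*(\delta).
\]
The bound on the last term uses only Definition~\ref{def:chain}, and not the size of the previous backward error. Let $\beta$ exceed this bound by $K^2\delta$, and also cover the initial error.

Then $B'$ is within $K^{-5}$ of $A_t+G$. Lemma~\ref{lem:near} gives $\gap(M)\ge4/K$ and a normalized eigenvector matrix $V_t$ of $B'$ with $\norm{V_t^{\pm1}}\le K/4$. The matrix $V_{t-1}^{-1}V_t$ diagonalizes $M$ and has column sums one, so it is $C_t$. Moreover $\norm{C_t^{\pm1}}\le K^2\le L$. Thus the hypotheses of Lemma~\ref{lem:secular} hold in Step 3.

Rounding the eigenvalues gives \eqref{eq:link}, $\gap(\Lambda_t)\ge1/K$, and $\norm{B_t-B'}\le K^2\delta$. This proves \eqref{eq:invariant}, and hence $\norm{B_t-A_t}\le\eps$ and $\norm{\Lambda_t}\le2$. The time bound follows from Lemma~\ref{lem:secular} and Theorem~\ref{thm:ds}. Outside the good event, we stop any operation that exceeds its time budget.
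\end{proof}

\subsection{Hermitian Matrices}

Let $\gamma$ be the largest power of two below $\eps^2/n^3$, and put $K=\gamma^{-9}$. A real diagonal matrix is \emph{on the grid} if its entries are distinct multiples of $\gamma$. The next lemma performs an update with one link and returns to the grid with a second.

\begin{lemma}[Rounding by a rank-one update]\label{lem:round}
Let $\Lambda$ be on the grid with $\norm\Lambda\le10$. Let $\norm x\le4$ and $|x_i|\ge\gamma$ for all $i$. For either sign, in deterministic time $\Ot(n)$ we can construct two links, with unitary factors $C',C''$, that end at a matrix $\Lambda''$ on the grid. With $C=C'C''$, they satisfy
\[
\norm{\Lambda\pm xx^*-C\Lambda''C^*}\le3n\gamma.
\]
\end{lemma}
\begin{proof}
By negating the matrices we may take the plus sign. Order the entries $\lambda_j$ of $\Lambda$ and the eigenvalues $\widehat\mu_j$ of $\Lambda+xx^*$ increasingly. Interlacing and Lemma~\ref{lem:secular}(a), with $L=1/\gamma$, give
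\[
\lambda_j+\gamma^8\le\widehat\mu_j\le\lambda_{j+1}-\gamma^8.
\]
Here and below, inequalities involving index $n+1$ are omitted. Parts (b) and (c), with $L=K$, give the first link. It ends at $\Lambda'=\diag(\mu_j)$, where $\mu_j$ is real and $|\mu_j-\widehat\mu_j|\le\delta$.

Put $\rho=\gamma^8/2$, and let $\nu_j$ be the least multiple of $\gamma$ that is at least $\mu_j+\rho$. The number $\lambda_{j+1}$ is one such multiple, so
\begin{equation}\label{eq:interlace}
\mu_j+\rho\le\nu_j\le\lambda_{j+1}\le\mu_{j+1}-\rho,\qquad\nu_j-\mu_j\le2\gamma.
\end{equation}
In particular, $\gap(\Lambda')\ge\gamma^8$ and $\Lambda''=\diag(\nu_j)$ is on the grid. Define the L\"owner weights
\[
w_i=(\nu_i-\mu_i)\prod_{j\ne i}\frac{\nu_j-\mu_i}{\mu_j-\mu_i}>0.
\]
Partial fractions give $\prod_j(z-\nu_j)/(z-\mu_j)=1-\sum_iw_i/(z-\mu_i)$. Thus, for $u_i=\sqrt{w_i}$, the matrix $\Lambda'+uu^\top$ has eigenvalues exactly $\nu_j$. Comparing traces gives $\norm u^2\le2n\gamma$.

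We next bound $w_i$ from below. The factors with $j>i$ are at least one. For $j<i-1$ we have $\mu_i-\nu_j\ge\mu_i-\mu_{j+1}$. For $i>1$, the product over $j<i$ therefore telescopes to at least $(\mu_i-\nu_{i-1})/(\mu_i-\mu_1)\ge\rho/40$. Hence $w_i\ge\rho^2/40\ge\gamma^{17}$ and $u_i\ge2/K$.

By \eqref{eq:interlace}, two logarithmic sums from Lemma~\ref{lem:sum}, with $\tau=\rho/4$, give all $\log w_i$. The only near pairs are the excluded pairs $(\mu_i,\mu_i)$. We thus obtain a real $\widetilde u$ with $\norm{\widetilde u-u}\le\delta$. The eigenvalues of $\Lambda'+\widetilde u\widetilde u^\top$ are within $3\delta$ of the $\nu_j$. Lemma~\ref{lem:secular}, with $L=K$, supplies its unitary eigenvector matrix $C''$. This gives the second link, which we end at $\Lambda''$. The total error is at most $\norm u^2+O(\delta)\le3n\gamma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hermitian}]
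Initialize by Lemma~\ref{lem:static} with $\sigma=\delta$, and move the eigenvalues onto the grid. This has backward error $O(n\gamma)$. Every update, including a diagonal one, has the form
\[
\alpha e_pe_q^\top+\bar\alpha e_qe_p^\top=u_+u_+^*-u_-u_-^*,\qquad u_\pm=(\alpha e_p\pm e_q)/\sqrt2,\quad|\alpha|\le2.
\]
For each of the two terms in turn, compute $x\approx V_t^{-1}u_\pm$ by \textsc{Query}. Replace entries of modulus below $\gamma$ by $\gamma$, and append the two links of Lemma~\ref{lem:round}.

All $V_t$ are exactly unitary. Each term therefore adds $O(n\gamma)+O_*(\delta)=O(n\gamma)$ to the backward error. After $3n$ updates the error is $O(n^2\gamma)=O(\eps^2/n)$. This also keeps $\norm{\Lambda_t}\le10$ throughout. The chain has at most $12n\le K$ links, so Theorem~\ref{thm:ds} applies.
\end{proof}

\subsection{Eigenvector Queries}

A column of $V_t$ is the checkpoint times a dense vector. We use the eigenvalue equation to express most of this product through a sparse vector.

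\begin{proof}[Proof of Theorem~\ref{thm:vectors}]
We may assume that $4$ divides $k$, so checkpoints fall between updates. For general matrices put $\tau=1/(8K)$. For Hermitian matrices let $\tau$ be a power of two in $[\eps/32,\eps/16]$.

At a checkpoint $s$, let $v_i$ be the columns of $V_s$, $w_i^\top$ the rows of $V_s^{-1}$, and $\lambda_i$ the entries of $\Lambda_s$. Call a dyadic square of side between $\tau$ and $8$ \emph{heavy} if it contains more than $k$ of the $\lambda_i$. For each heavy square $S$, with center $\zeta$ and side $\ell$, compute from the checkpoint the matrices
\[
M_{S,r}=\sum_{\lambda_i\in S}\left(\frac{\lambda_i-\zeta}{\ell}\right)^rv_iw_i^\top,\qquad 0\le r\le O(\log K),
\]
with error $O_*(\delta)$. For each side length and each $r$, this costs $O(n/k)\MM(n,k,n)$. We spread the work over the same $k$ links as the checkpoint computation. This gives the update and preprocessing bounds.

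Consider a query at link $t$ for the $j$th entry $z$ of $\Lambda_t$. Let $s\ge t-2k$ be the latest finished checkpoint. Compute $a=P_{s,t}e_j$ by Lemma~\ref{lem:stable}. The vector $v=V_sa$ is an eigenvector of $B_t=V_t\Lambda_tV_t^{-1}$, and $\norm v\ge1/K$. Since $\norm{A-B_t}\le0.6\eps$, it suffices to compute $v$ with relative error $\eps/20$.

Let $\Delta$ be the change in $A$ since the checkpoint. It is supported on $Q\times Q$ for a set $Q$ of at most $4k$ coordinates. We can compute the sparse vector $h=\Delta v$ from these rows of the checkpoint in time $\Ot(nk)$. Put $\xi=\norm{B_t-B_s-\Delta}$. In the general case $G$ cancels and $\xi=O_*(\delta)$. In the Hermitian case $\xi=O(\eps^2/n)$.

We have $(z-\Lambda_s)a=V_s^{-1}(B_t-B_s)v$. So for every set $I$ of indices far from $z$,
\begin{equation}\label{eq:sparse}
\Bigl\lVert\sum_{i\in I}v_ia_i-\sum_{i\in I}\frac{v_iw_i^\top h}{z-\lambda_i}\Bigr\rVert\le\frac{\norm{V_s}\norm{V_s^{-1}}\,\xi}{\tau}\norm v\le\frac\eps{40}\norm v.
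\end{equation}
The last step holds for large $c$ in the general case, and because $V_s$ is unitary in the Hermitian case.

The far indices are partitioned by $O(\log K)$ partners of squares containing $z$. Let $I$ consist of the indices in the heavy partners. By \eqref{eq:multipole}, the second sum in \eqref{eq:sparse} is a linear combination of $\Ot(1)$ vectors $M_{S,r}h$. Each costs $\Ot(nk)$. For the $\Ot(k)$ other far indices, and for the near indices if there are at most $4k$, add the vectors $v_ia_i$ directly. All further errors are $O_*(\delta)$. In the general case at most one index is near, so this case is complete.

In the Hermitian case there may be more than $4k$ near indices. Let $Z$ consist of $4k+1$ of the corresponding orthonormal columns of $V_s$. Its rows in $Q$ form a matrix $Z_Q$ with a nontrivial kernel. Applying Lemma~\ref{lem:static} to $Z_Q^*Z_Q$ gives, in time $\Ot(k^\omega)$, a unit vector $u$ with $\norm{Z_Qu}\le\eps/10$, up to negligible rounding. Return $Zu$. Its residual is at most
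\[
\norm{(B_s-z)Zu}+\norm{A-\Delta-B_s}+\norm{\Delta Zu}\le3\tau+O(\eps^2/n)+\eps/5<\eps/2.\qedhere
\]
\end{proof}

\paragraph{Exponents.}
Put $k=n^\mu$ and use \eqref{eq:rect}. The exponents in \eqref{eq:time} are $1+\mu$ and $1-2\mu+\mu\,\omega(1/\mu)\le2-\mu+\mu^2/4$. At $\mu=4-2\sqrt3$, both are below $1.536$. The exponents in Theorem~\ref{thm:vectors} are at most $1+\mu$, $9\mu/4$ and $2-\mu+1/(4\mu)$. At $\mu=(1+\sqrt3)/4$, all are below $1.684$.

\section{Extreme Eigenvalues Using Inverse Maintenance}\label{sec:extreme}

This section proves Theorem~\ref{thm:extreme}. The data structure has a constant number of levels, which keep fewer and fewer of the top eigenvalues. The top level is periodically recomputed from the input, and each other level is computed from those above it. We can therefore afford to lose a constant factor in the number of accurate bits at each level.

\subsection{Two Rational Approximations}

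For an integer $p\ge2$, let $\Omega_p=\{z:\re z\ge0,\ 2^{-p}\le|z|\le2^p\}$. The second approximation below is of the kind introduced by Newman \cite{New64}.

\begin{lemma}\label{lem:rational}
There are $O(p^2)$ nodes $z_s$ and $\zeta_s$ with the following properties.
\begin{enumerate}
\item[(a)] For each $z\in\Omega_p$ there are coefficients $c_s(z)$ such that
$\bigl|\frac1{z-x}-\sum_s\frac{c_s(z)}{z_s-x}\bigr|\le2^{-p}$ for all real $x\le0$.
\item[(b)] There are coefficients $a_0,a_s$ such that
$\bigl|x_+-a_0-\frac x2-\sum_s\frac{a_s}{\zeta_s-x}\bigr|\le2^{-p}$ for all $x\in[-4,4]$.
\end{enumerate}
Every node has nonnegative real part, and imaginary part of modulus at least $2^{-O(p)}$. All nodes and coefficients have modulus $2^{O(p)}$ and can be computed to $O(p)$ bits in time polynomial in $p$.
\end{lemma}
\begin{proof}
(a) Cover $\Omega_p$ by discs $D(w,|w|/20)$ with $\re w\ge0$ and $|\im w|\ge|w|/40$. A constant number suffices for each dyadic annulus. In each disc take the $p$ nodes $z_s=w+s|w|/(20p)$, for $0\le s<p$. For $z$ in that disc, let $c_s(z)$ be the Lagrange interpolation coefficients. Then $|c_s(z)|\le(2p)^{p-1}/(s!\,(p-1-s)!)=2^{O(p)}$. The interpolation error for $1/(z-x)$ is exactly
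\[
\frac1{z-x}\prod_s\frac{z-z_s}{x-z_s}.
\]
Since $|z-z_s|\le|w|/10$ and $|x-z_s|\ge|w|$, its modulus is at most $2^p10^{-p}$.

(b) We have $x_+=\frac x2+\frac1\pi\int_0^\infty\frac{x^2}{x^2+t^2}\,dt$. Restricting to $2^{-p-2}\le t\le2^{p+6}$ changes this by at most $2^{-p-1}$. For each dyadic interval $[T,2T]$, the integrand is analytic and bounded by one on $|t-3T/2|\le T$, because $\re t^2>0$ there. Gauss quadrature with $q$ nodes thus has error $T2^{-\Omega(q)}$, uniformly in $x$. Take $q=O(p)$, and at each quadrature node use
\[
\frac{x^2}{x^2+t^2}=1-\frac{\mathrm it}2\left(\frac1{\mathrm it-x}-\frac1{-\mathrm it-x}\right).\qedhere
\]
\end{proof}

\subsection{Maintaining the Levels}

Fix $\eta>0$. Choose powers of two $k_0>k_1>\dots>k_h$ with
\[
n\le k_0<2n,\qquad n^a\le k_h<2n^a,\qquad k_{\ell-1}/k_\ell=O(n^\eta),\qquad h=O(1/\eta).
\]
Put $\sigma=\eps/(h+2)$. Every $k_\ell$ updates we start a new \emph{version} of level $\ell$, and we finish it within $k_\ell/2$ updates. Its matrix $B_\ell$ is the value of $A$ when it starts. Its parent is the latest finished version of level $\ell-1$ at that time. Versions are never modified, and are kept while a descendant needs them. Preprocessing builds one version of every level.

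Fix a version and its ancestors. The matrices $B_{\ell-1}$ and $B_\ell$ are at most $2k_{\ell-1}$ updates apart. So $B_\ell-B_{\ell-1}=USU^*$, where $U$ consists of at most $4k_{\ell-1}$ columns of the identity and $\norm S\le2$.

Set $\theta_0=-1$, and use the convention $\lambda_r(B_\ell)=-1$ for $r>n$. Level $\ell\ge1$ chooses a threshold
\begin{equation}\label{eq:threshold}
\theta_\ell\in[\theta^*,\theta^*+\sigma],\qquad\text{where }\theta^*=\max\{\theta_{\ell-1},\lambda_{8k_\ell}(B_\ell)\}.
\end{equation}
Since $8k_\ell+4k_{\ell-1}\le8k_{\ell-1}$, interlacing gives $\lambda_{8k_\ell}(B_\ell)\ge\lambda_{8k_{\ell-1}}(B_{\ell-1})$. By induction,
\begin{equation}\label{eq:window}
\lambda_{8k_\ell}(B_\ell)\le\theta_\ell\le\lambda_{8k_\ell}(B_\ell)+\ell\sigma.
\end{equation}
Define the exact matrices
\[
N_\ell=(B_\ell-\theta_\ell)_+,\qquad R_\ell(z)=(z-B_\ell+N_\ell)^{-1},\qquad D_\ell(z)=R_\ell(z)-R_{\ell-1}(z).
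\]
The rank of $N_\ell$ is less than $8k_\ell$, and the spectrum of $B_\ell-N_\ell$ lies in $[-1,\theta_\ell]$. Also $R_0(z)=I/(z+1)$ and $R_\ell=R_0+D_1+\dots+D_\ell$.

A version \emph{of precision $p$} stores $\theta_\ell$ and a matrix $Y_\ell$ with at most $8k_\ell$ columns such that $\norm{Y_\ell Y_\ell^*-N_\ell}\le2^{-p}$. If $\ell\ge1$, it also stores the matrices $D_\ell(\theta_\ell+z_s)$ for the nodes of Lemma~\ref{lem:rational}(a). They are stored explicitly if $k_{\ell-1}>n^b$, and otherwise as products with inner dimension $O(k_{\ell-1})$.

Since $\theta_\ell\ge\theta_{\ell-1}$, Lemma~\ref{lem:rational}(a) applies to both resolvents in $D_\ell$. We require the stored matrices to have error $2^{-C_1p}$, for a large absolute constant $C_1$. Then their linear combinations give $D_\ell(\theta_\ell+z)$ to within $3\cdot2^{-p}$, for every $z\in\Omega_p$.

\begin{lemma}[Building a level]\label{lem:level}
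There is an absolute constant $C$ with the following property. Let $p\ge\log_2(n/\sigma)$, and suppose all ancestors have precision at least $Cp$ and at most $O(\log(n/\eps))$. Put $m=k_{\ell-1}$. Then a version of level $\ell$ of precision $p$ can be built in time
\[
\Ot(nm^{\omega-1})+\begin{cases}\Ot(\MM(n,m,n))&\text{if }m>n^b,\\ \Ot(\MM(n,n^b,m))&\text{otherwise.}\end{cases}
\]
\end{lemma}
\begin{proof}
Put $H_j(z)=(z-\theta_j-N_j)^{-1}-(z-\theta_j)^{-1}I$. Checking each eigenvalue gives
\begin{equation}\label{eq:split}
(z-B_j)^{-1}=R_j(z)+H_j(z).
\end{equation}
Replacing $N_j$ by $Y_jY_j^*$ changes $H_j(z)$ by at most $\norm{Y_jY_j^*-N_j}/|\im z|^2$. It yields the factored form $Y_j(z-\theta_j-Y_j^*Y_j)^{-1}Y_j^*/(z-\theta_j)$.

\emph{Step 1: updating the resolvent.}
Let $\re z\ge\theta_{\ell-1}$, $|\im z|\ge2^{-O(p)}$ and $|z|\le2^{O(p)}$. Write $W=(z-B_{\ell-1})^{-1}$. The Woodbury identity gives
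\[
T(z):=(z-B_\ell)^{-1}-W=WUS\,(I-U^*WUS)^{-1}U^*W.
\]
The middle inverse equals $I+U^*(z-B_\ell)^{-1}US$, so every factor has norm $2^{O(p)}$. For large $C$, each $z-\theta_j$ with $j<\ell$ lies in the interpolation region of ancestor $j$. By \eqref{eq:split}, the stored data give $WU$ and $U^*W$ with error $2^{O(p)-Cp}$. We therefore obtain $T(z)$ in factored form, with inner dimension $O(m)$ and error $2^{O(p)-Cp}$. The constants in $O(p)$ do not depend on $C$.

Reading the required rows and columns of explicit matrices costs $\Ot(nm)$. Factored matrices $D_j$ occur only if $m\le n^b$, and cost $\Ot(\MM(n,n^b,m))$. The remaining work is $\Ot(nm^{\omega-1})$.

\emph{Step 2: moving the threshold.}
Let $N'=(B_\ell-\theta_{\ell-1})_+$. Apply Lemma~\ref{lem:rational}(b), with parameter $p'=C_2p$, to $B_\ell-\theta_{\ell-1}$ and to $B_{\ell-1}-\theta_{\ell-1}$. Subtracting gives
\[
\Bigl\lVert N'-N_{\ell-1}-\tfrac12USU^*-\sum_sa_sT(\theta_{\ell-1}+\zeta_s)\Bigr\rVert\le2\cdot2^{-p'}.
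\]
By Step 1, if $C$ is large compared with $C_2$, we obtain $X_1,X_2$ with $\norm{N'-X_1X_2^*}=O(2^{-p'})$. They have $\Ot(m)$ columns and norm $2^{O(p')}$.

We compress this representation. Let $\xi=2^{-O(p')}$ be small enough. Diagonalize $X_1^*X_1$ by Lemma~\ref{lem:static}, with error much smaller than $\xi^3$. Let $(Z,\Sigma)$ be the eigenpairs with eigenvalue at least $\xi^2$. Then $Q=X_1Z\Sigma^{-1/2}$ is within $O(\xi)$ of a matrix with orthonormal columns, and $X_1$ is within $O(\xi)$ of a matrix with columns in the range of $Q$. As $N'$ is Hermitian, $\norm{N'-QQ^*N'QQ^*}=O(2^{-p'})$. Now diagonalize the Hermitian part of $Q^*X_1X_2^*Q$. This gives the nonzero eigenpairs of a Hermitian matrix within $O(2^{-p'})$ of $N'$, in total time $\Ot(nm^{\omega-1})$.

The number $\theta^*-\theta_{\ell-1}$ is the $8k_\ell$th largest eigenvalue of $N'$, or zero if $8k_\ell>n$. By Weyl's inequality we can therefore choose $\theta_\ell$ as in \eqref{eq:threshold}. Moreover $N_\ell=(N'-(\theta_\ell-\theta_{\ell-1}))_+$. Apply this function to the computed eigenvalues, keep the largest $8k_\ell$, and scale the eigenvectors by the square roots. By the Lipschitz bound, the resulting $Y_\ell$ satisfies $\norm{Y_\ell Y_\ell^*-N_\ell}=O(\sqrt n\,2^{-p'})$.

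\emph{Step 3: storing the differences.}
By \eqref{eq:split}, $D_\ell=H_{\ell-1}+T-H_\ell$. Evaluate this at the points $\theta_\ell+z_s$. Choosing first $C_2$ and then $C$ large enough makes the error at most $2^{-C_1p}$. The result has inner dimension $O(m)$. If $m>n^b$, multiply it out, in time $\Ot(\MM(n,m,n))$.
\end{proof}

\subsection{Answering Queries}

\begin{proof}[Proof of Theorem~\ref{thm:extreme}]
Give level $\ell$ precision $C^{h-\ell}p$, where $p=\lceil10\log_2(n/\sigma)\rceil$. Since $h$ is constant, all precisions are $O(\log(n/\eps))$. Level $0$ needs only $Y_0\approx(B_0+I)^{1/2}$, which Lemma~\ref{lem:static} provides. For the other levels, divide the cost in Lemma~\ref{lem:level} by $k_\ell/2$. Splitting products into blocks shows that, up to a factor $n^\eta$, the cost per update is
\[
\Ot\left(n^{\omega-1}+\frac{\MM(n,n^b,n)}{n^b}+\frac{\MM(n,n^b,n^a)}{n^a}\right).
\]
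The first term is dominated by the second.

A version of level $h$ answers queries between $k_h$ and $2k_h$ updates after it starts; the initial version serves from the beginning. During this time $A=B_h+USU^*$, where $U$ selects at most $4k_h$ coordinates. We precompute $Y_h^*Y_h$. For every stored matrix $D$ of this version and its ancestors, we also keep the table $U^*DU$. An update adds $O(k_h)$ entries to each table, and an entry costs $\Ot(n^b)$. This gives the term $n^{a+b}$. A new version fills its tables at double speed during the $k_h/2$ updates between its completion and its first use.

Let $r\le n^a$ be the query, and write $\theta=\theta_h$ and $Y=Y_h$. Interlacing and \eqref{eq:window} give
\begin{equation}\label{eq:lower}
\lambda_r(A)\ge\lambda_{8k_h}(B_h)\ge\theta-h\sigma.
\end{equation}
We describe how to compare $\lambda_r(A)$ with a number $x\in[\theta+\sigma,2]$. Put $R=R_h(x)$, so that $I/3\preceq R\preceq I/\sigma$. Let $\phi$ be the $r$th largest eigenvalue of
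\[
R^{1/2}(N_h+USU^*)R^{1/2}=I+R^{1/2}(A-x)R^{1/2}.
\]
By Ostrowski's theorem, $\phi=1+t(\lambda_r(A)-x)$ for some $t\ge1/3$.

Let $Z=[\,Y\ \ U\,]$, $J=\diag(I,S)$ and $\Gamma=Z^*RZ$. The matrix above is within $2^{-p}/\sigma$ of $R^{1/2}ZJZ^*R^{1/2}$. The latter has the same nonzero eigenvalues as $\Gamma^{1/2}J\Gamma^{1/2}$, whose order is $O(k_h)$.

We can form $\Gamma$ in time $\Ot(k_h^2)$. Its block $U^*RU$ is interpolated from the tables. For the other blocks, put $E=R-I/(x-\theta)$. Since $EN_h=0$,
\[
\norm{EY}^2=\norm{E(YY^*-N_h)E}\le2^{-p}/\sigma^2.
\]
So we may replace $RY$ by $Y/(x-\theta)$, and we obtain $\Gamma$ with error $O(2^{-p/2}/\sigma)$. Symmetrize this approximation and take its positive part. Two calls to Lemma~\ref{lem:static} then give the eigenvalues of $\Gamma^{1/2}J\Gamma^{1/2}$ with error $O(2^{-p/4}/\sigma)$. Thus we compute $\max\{\phi,0\}$ to within $\sigma/4$, in time $\Ot(n^{a\omega})$.

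If the estimate is at least one, then $\lambda_r(A)\ge x-\sigma$. Otherwise $\lambda_r(A)\le x+\sigma$. Use this test to bisect the interval $[x_-,x_+]=[\theta+\sigma,2]$. By \eqref{eq:lower}, the invariant $x_--(h+1)\sigma\le\lambda_r(A)\le x_++\sigma$ holds throughout. When $x_+-x_-\le\sigma$, return $x_-$. The error is at most $(h+2)\sigma=\eps$.

Finally, $\MM(n,n^a,n^b)=O(n^{1-b}\MM(n^b,n^a,n^b))$. For $a=0.512$ and $b=0.8$, \eqref{eq:rect} bounds the four exponents by
\[
a+b=1.312,\qquad1+\frac{b^2}{4a}=1.3125,\qquad1+\frac1{4b}=1.3125,\qquad\frac{9a}4=1.152.\qedhere
\]
\end{proof}

\begin{remark}
Conversely, extreme eigenvalues are at least as hard as inverse maintenance for matrices with $I/\kappa\preceq M\preceq I$. For $t\ge0$, Ostrowski's theorem shows that $\lambda_{\min}(M-tuu^*)$ equals $1-t\,u^*M^{-1}u$ times a factor of at least $1/\kappa$. If $u$ has at most two nonzero entries, each of modulus one, bisection on $t$ finds $u^*M^{-1}u$ to within $\eps$. It uses $O(\log(\kappa/\eps))$ updates and queries of accuracy $(\eps/\kappa)^{O(1)}$. Polarization then gives any entry of $M^{-1}$.
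\end{remark}

\section{Open Problems}

\paragraph{Adaptive updates for general matrices.}
The outputs in Theorem~\ref{thm:general} reveal information about the perturbation $G$, so Lemma~\ref{lem:near} does not cover an adaptive adversary. Is there an analogue of Lemma~\ref{lem:round} that also controls the conditioning of the eigenvectors?

\paragraph{Faster eigenvector queries.}
Theorem~\ref{thm:vectors} stores $\Ot(n/k)$ dense matrices, and rebuilding them determines its update time. Can a whole eigenvector be returned within the bound \eqref{eq:time}, using nearly quadratic space?

\paragraph{Dependence on the accuracy.}
The inverse maintenance of \cite{GPV23} costs time nearly linear in the number of accurate bits. Our series expansions and rational approximations add further powers of $\log(1/\eps)$. We do not know whether these can be removed while keeping the same exponents of $n$.

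\begin{thebibliography}{BGKS23}
\small
\bibitem[ABGZ24]{ABGZ24} E. Anand, J. van den Brand, M. Ghadiri and D. J. Zhang. The bit complexity of dynamic algebraic formulas and their determinants. ICALP 2024.
\bibitem[ADV+25]{ADV25} J. Alman, R. Duan, V. Vassilevska Williams, Y. Xu, Z. Xu and R. Zhou. More asymmetry yields faster matrix multiplication. SODA 2025.
\bibitem[AS25]{AS25} D. Adil and T. Saranurak. Decremental $(1+\epsilon)$-approximate maximum eigenvector: dynamic power method. ICALP 2025. arXiv:2402.17929.
\bibitem[BCKS21]{BCKS21} B. Beckermann, A. Cortinovis, D. Kressner and M. Schweitzer. Low-rank updates of matrix functions II: rational Krylov methods. \emph{SIAM J. Numer. Anal.} 59, 2021.
\bibitem[BGKS23]{BGKS23} J. Banks, J. Garza-Vargas, A. Kulkarni and N. Srivastava. Pseudospectral shattering, the sign function, and diagonalization in nearly matrix multiplication time. \emph{Found. Comput. Math.} 23, 2023.
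\bibitem[Bha97]{Bha97} R. Bhatia. \emph{Matrix Analysis}. Springer, 1997.
\bibitem[BKP26]{BKP26} J. van den Brand, A. Karczmarz and A. Patel. Dynamic distances without matrix inverse. arXiv:2610.28573, 2026.
\bibitem[BNS78]{BNS78} J. R. Bunch, C. P. Nielsen and D. C. Sorensen. Rank-one modification of the symmetric eigenproblem. \emph{Numer. Math.} 31, 1978.
\bibitem[BNS19]{BNS19} J. van den Brand, D. Nanongkai and T. Saranurak. Dynamic matrix inverse: improved algorithms and matching conditional lower bounds. FOCS 2019.
\bibitem[Cup81]{Cup81} J. J. M. Cuppen. A divide and conquer method for the symmetric tridiagonal eigenproblem. \emph{Numer. Math.} 36, 1981.
\bibitem[DDH07]{DDH07} J. Demmel, I. Dumitriu and O. Holtz. Fast linear algebra is stable. \emph{Numer. Math.} 108, 2007.
\bibitem[FS11]{FS11} G. S. Frandsen and P. Sankowski. Dynamic normal forms and dynamic characteristic polynomial. \emph{Theoret. Comput. Sci.} 412, 2011.
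\bibitem[GE95]{GE95} M. Gu and S. C. Eisenstat. A divide-and-conquer algorithm for the symmetric tridiagonal eigenproblem. \emph{SIAM J. Matrix Anal. Appl.} 16, 1995.
\bibitem[GPV23]{GPV23} M. Ghadiri, R. Peng and S. S. Vempala. The bit complexity of efficient continuous optimization. FOCS 2023. arXiv:2304.02124.
\bibitem[GR87]{GR87} L. Greengard and V. Rokhlin. A fast algorithm for particle simulations. \emph{J. Comput. Phys.} 73, 1987.
\bibitem[HJ13]{HJ13} R. A. Horn and C. R. Johnson. \emph{Matrix Analysis}, second edition. Cambridge University Press, 2013.
\bibitem[Mor21]{Mor21} G. Moroz. New data structure for univariate polynomial approximation and applications to root isolation, numerical multipoint evaluation, and other problems. FOCS 2021.
\bibitem[New64]{New64} D. J. Newman. Rational approximation to $|x|$. \emph{Michigan Math. J.} 11, 1964.
\bibitem[Ope26]{Ope26} OpenAI. An upper bound of 9/4 for the matrix multiplication exponent. Preprint, github.com/openai/math, 2026.
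\bibitem[Pan02]{Pan02} V. Y. Pan. Univariate polynomials: nearly optimal algorithms for numerical factorization and root-finding. \emph{J. Symbolic Comput.} 33, 2002.
\bibitem[Pan15]{Pan15} V. Y. Pan. Transformations of matrix structures work again. \emph{Linear Algebra Appl.} 465, 2015.
\bibitem[San04]{San04} P. Sankowski. Dynamic transitive closure via dynamic matrix inverse. FOCS 2004.
\bibitem[Sob25]{Sob25} A. Sobczyk. Deterministic complexity analysis of Hermitian eigenproblems. ICALP 2025. arXiv:2410.21550.
\bibitem[Uzn26]{Uzn26} P. Uzna\'nski. Rectangular matrix multiplication from polynomial products. arXiv:2610.10494, 2026.
\end{thebibliography}

\end{document}
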